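\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\pp}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\bw}{\mathbf w}
\newcommand{\cT}{\mathcal T}
\newcommand{\cS}{\mathcal S}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\cB}{\mathcal B}
\newcommand{\sC}{\mathsf C}
\newcommand{\av}[1]{\langle #1\rangle}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\numberwithin{equation}{section}

\begin{document}

\title{Multiple interfaces in semilinear wave equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider $\ve^2\Box u=W'(u)$, where $W$ is a double-well potential. Del Pino, Jerrard and Musso built solutions with one transition layer along a timelike minimal hypersurface $\Gamma\subset\R^{1+n}$. We build solutions with any number of layers, at mutual distances of order $\ve|\log\ve|$, whose motion is governed by a Jacobi--Toda system of wave equations. A closed analytic $\Gamma$ carries such a smooth foliation if and only if it has a positive Jacobi field or its shape operator satisfies $\operatorname{tr}A^2>0$ everywhere. A positive Jacobi field always exists when $n=2$, and on bounded parts of any spatially noncompact $\Gamma$. For every $n\ge3$ we construct a closed $\Gamma$ on which both conditions fail.
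\end{abstract}

\maketitle

\section{Introduction}

We study the equation
\begin{equation}\label{eq}
S(u):=\ve^2\Box u-W'(u)=0,\qquad \Box=-\pp_t^2+\Delta_x,\quad x\in\R^n,\quad n\ge2,
\end{equation}
for small $\ve>0$. Here $W\in C^\infty(\R)$ satisfies
\[
W>0\ \text{ in }(-1,1),\qquad W(\pm1)=W'(\pm1)=0,\qquad W''(\pm1)=\kappa_\pm^2,\quad\kappa_\pm>0 .
\]
The model case is $W=\frac14(1-u^2)^2$. No symmetry or growth condition is imposed.

Let $\Gamma$ be a timelike minimal hypersurface with compact time slices and zero initial velocity. For even $W$, del Pino, Jerrard and Musso \cite[Theorem 1]{DJM} constructed solutions of \eqref{eq} that pass once from $-1$ to $1$ across $\Gamma$, and described them pointwise to high order. For the elliptic Allen--Cahn equation, many layers can collapse onto one minimal hypersurface. This phenomenon, called interface foliation \cite{DKWY}, is among the motivations given in \cite{DJM}. The purpose of this paper is to extend their theorem to any number of layers, and to decide on which $\Gamma$ this is possible.

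\subsection{Preliminaries}
Let $w$ be the increasing solution of $w''=W'(w)$, $w(\pm\infty)=\pm1$, translated so that $\int\zeta w'^2\,d\zeta=0$. Put $\sigma=\int w'^2$. There are $a_\pm>0$ with
\[
w(\zeta)=\pm\big(1-a_\pm e^{-\kappa_\pm|\zeta|}\big)+O(e^{-2\kappa_\pm|\zeta|})\quad\text{as }\zeta\to\pm\infty,
\]
and this expansion may be differentiated.

Throughout, $\Gamma$ is a smooth, connected, properly embedded timelike hypersurface of $(T_-,T_+)\times\R^n$ with zero Minkowskian mean curvature, where $T_-<0<T<T_+$. Its initial velocity is arbitrary. It is globally hyperbolic and its time slices are connected. We call $\Gamma$ \emph{closed} if the slices are compact, and then set $K=[0,T]\times\R^n$. Otherwise $K=[0,T]\times\overline B_R$, with $R$ arbitrary but fixed. We write $\Gamma_K=\Gamma\cap K$.

Let $\nu$ be a unit normal and $A=-d\nu$ the shape operator. The Jacobi operator is
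\[
J=\Box_\Gamma+q,\qquad q=\operatorname{tr}A^2 .
\]
Since the metric is indefinite, $q$ may have either sign. A \emph{positive Jacobi field} is a smooth solution of $Jv=0$ on $\Gamma$ that is positive on $\Gamma_K$.

We denote by $G$ a relatively compact neighborhood of $\Gamma_K$ in $\Gamma$, and put $\cN=\{y+z\nu(y):y\in G,\ |z|<r\}$. Both may be shrunk, independently of $\ve$. We set
\[
\zeta=z/\ve,\qquad L=|\log\ve| .
\]
Fix $m\ge1$ and let $\iota_j=(-1)^{j+1}$. Write $\kappa_j,a_j$ for the constants of the well $\iota_j$, and $c_j=2\kappa_j^2a_j^2/\sigma$. For functions $h_1<\dots<h_m$ on $G$ define
\[
w_j=w\big(\iota_j(\zeta-h_j(y))\big),\qquad \bw_h=-1+\sum_{j=1}^m(w_j-\iota_{j-1}),\qquad e_j=e^{-\kappa_j(h_{j+1}-h_j)},
\]
with $e_0=e_m=0$. The limit phase $\mathbb I$ equals $\iota_m$ on the side of $\Gamma$ into which $\nu$ points, and $-1$ on the other side. The \emph{Jacobi--Toda system} is $\cJ(h)=0$, where
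\begin{equation}\label{toda}
\cJ_j(h)=\Box_\Gamma h_j+qh_j-\ve^{-2}(c_{j-1}e_{j-1}-c_je_j),\qquad 1\le j\le m .
\end{equation}

A family of smooth functions of $y$, indexed by $\ve$, belongs to $\cT^a$ if each derivative is $O(\ve^{a-\eta})$ on compact sets for every $\eta>0$. The parameter may be restricted to a sequence. We call $h=h^\ve$ \emph{admissible} if
\begin{equation}\label{adm}
h\in\cT^0,\qquad \|h\|_{C^2}\le CL,\qquad \delta:=\max_je_j\le C\ve^2L .
\end{equation}
For solutions of $\cJ(h)=0$, the last bound follows from the second.

\subsection{Statement of the main results}

\begin{theorem}\label{t1}
Let $h$ be admissible with $\cJ(h)=0$, or more generally $\cJ(h)\in\cT^1$, and let $l\in\mathbb N$. For small $\ve$ there is a smooth solution $u_\ve$ of \eqref{eq} on a fixed neighborhood of $K$, and there is $k$ with $k-h\in\cT^1$, such that
\[
\sum_{i\le l}\ve^i\,|D^i_{t,x}(u_\ve-\bw_k)|\le C\ve^2L^2\ \text{ in }\cN,\qquad \|u_\ve-\mathbb I\|_{C^l(K\setminus\cN)}\le C\ve^l .
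\]
Conversely, if $h$ is admissible and solutions of \eqref{eq} satisfy $u_\ve-\bw_h=o(\ve)$ uniformly in $\cN$, then $\cJ(h)\to0$ locally uniformly in $G$.
\end{theorem}

For $m=1$ and $h=0$, no factor $L$ or $\ve^{-\eta}$ arises in Section \ref{s2}. We then get $k=O(\ve)$ and an error $O(\ve^2)$, which is the expansion of \cite{DJM}.

\begin{definition}\label{d1}
We say that $\Gamma$ \emph{carries $m$ layers} if, along a sequence $\ve\to0$, there are solutions $u_\ve$ of \eqref{eq} on a fixed neighborhood of $K$ and functions $h=h^\ve$ such that $u_\ve\to\mathbb I$ uniformly in $K\setminus\cN$ and
\[
|u_\ve-\bw_h|\le C\ve\ \text{ in }\cN,\qquad \|h\|_{C^l(G)}\le C_lL\ \text{ for all }l,\qquad \inf_{G,\,j}\,(h_{j+1}-h_j)\to\infty .
\]
\end{definition}

\begin{theorem}\label{t2}
\begin{itemize}
\item[(a)] If $\Gamma$ has a positive Jacobi field, it carries $m$ layers for every $m$, and all small $\ve$ may be used.
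\item[(b)] If $\Gamma$ is closed and $q>0$ on $\Gamma_K$, it carries $m$ layers for every $m$, with
\[
\kappa_j(h_{j+1}-h_j)=2L-\log L+O(1).
\]
\item[(c)] Let $\Gamma$ be closed, and suppose that $q$ has no zero of infinite order in $\Gamma_K$. If $\Gamma$ carries $m$ layers for some $m\ge2$, then it has a positive Jacobi field or $q>0$ on $\Gamma_K$.
\end{itemize}
\end{theorem}

If $q\equiv0$, the constants are Jacobi fields. So Theorem \ref{t2} gives a necessary and sufficient condition for every closed analytic $\Gamma$. Part (a) always applies when $T$ is small. The next result settles whether the condition is automatic for arbitrary $T$.

\begin{theorem}\label{t3}
\begin{itemize}
\item[(a)] If $n=2$, or if $\Gamma$ is not closed, then $\Gamma$ has a positive Jacobi field. It therefore carries any number of layers.
\item[(b)] For every $n\ge3$ there is a closed analytic $\Gamma$, with $T=1$, which has no positive Jacobi field and on which $q|_{\Gamma_K}$ changes sign. It carries $m$ layers only for $m=1$.
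\end{itemize}
\end{theorem}

The nonexistence statements concern foliations that are smooth on the scale $\ve L$, as in Definition \ref{d1}. We do not exclude rougher ways of reaching higher multiplicity, such as analogs of the bouncing layers of \cite{LPW}.

\subsection{Relation to prior work}
The first rigorous derivation of the minimal surface law from \eqref{eq} is due to Jerrard \cite{J}. It was refined for $n=2$ in \cite{EJ}. These papers and \cite{DJM} treat a single layer. On the line, the attractive Toda law for kinks and antikinks is established in \cite{JKL,JL}. We know of no earlier construction of interacting layers along a curved timelike hypersurface.

Theorem \ref{t2}(b) is a Lorentzian counterpart of the theorem of del Pino, Kowalczyk, Wei and Yang \cite{DKWY}. As there, and as in \cite{MM}, a sequence of $\ve$ is chosen to avoid resonances. In the elliptic theory, Toda systems and positive Jacobi fields are extracted from stable solutions by Wang and Wei \cite{WW} and by Chodosh and Mantoulidis \cite{CM}.

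From \cite{DJM} we take the plan of the proof of Theorem \ref{t1}: an approximation of high order, a time function adapted to $\Gamma$, and an energy estimate that splits off the translation mode. That estimate uses that the layer lies within $O(\ve^2)$ of $\Gamma$. Our layers are displaced by $\ve L$ and move relative to each other. We therefore use a multiplier that follows each layer, and accept a growth rate $O(L)$, which costs only a power of $\ve$.

The example in Theorem \ref{t3}(b) is a tube held open by short waves. That short waves alter the mean motion of an interface goes back at least to Neu \cite{Neu}. Their profile solves a periodic form of the diffractive Hunter--Saxton equation of Al\`\i\ and Hunter \cite{AH}. We analyze it by averaging, in the manner of \cite{Sch}, and with classical Riesz products.

\section{Construction of an approximation}\label{s2}

\subsection{Interaction of the layers}
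In the coordinates $(y,z)$ the flat metric is $dz^2+g_z$, where $g_z=g((1-zA)\cdot,(1-zA)\cdot)$. As $\operatorname{tr}A=0$,
\begin{equation}\label{vol}
\det(1-zA)=1+O(z^2),\qquad H:=-\pp_z\log\det(1-zA)=qz+O(z^2).
\end{equation}
From $\Box=\pp_z^2-H\pp_z+\Box_{g_z}$ we get
\[
\ve^2\Box=\pp_\zeta^2+\ve^2\cD,\qquad \cD=\cD_0+\ve\cD_1,\qquad \cD_0=\Box_\Gamma-q\zeta\pp_\zeta .
\]
The coefficients of $\cD_1$ are $\zeta$ or $\zeta^2$ times smooth functions of $(y,\ve\zeta)$. We extend these functions to all $z\in\R$ with compact support in $z$.

We write $F\in\cS^a$ if each derivative of $F(y,\zeta)$, multiplied by any power of $\zeta$, is $O(\ve^{a-\eta})$ for every $\eta>0$, locally uniformly in $y$. Primes denote $\pp_\zeta$. The midpoints $\frac12(h_j+h_{j+1})$ cut $\R$ into intervals $I_1,\dots,I_m$ with $h_j\in I_j$.

\begin{lemma}\label{inter}
Let $h\in\R^m$ with $\delta$ small. Put $E=\bw_h''-W'(\bw_h)$ and $\kappa=\min\kappa_\pm$. Then
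\begin{gather}
|E|+|(W''(\bw_h)-W''(w_j))w_j'|+\sum_{i\ne j}|w_i'w_j'|\le C\delta\,e^{-\kappa\operatorname{dist}(\zeta,[h_1,h_m])},\label{i1}\\
\Big|\int Ew_j'\,d\zeta-\sigma(c_{j-1}e_{j-1}-c_je_j)\Big|\le C\delta^{3/2}.\label{i2}
\end{gather}
The same bounds hold for all derivatives of these expressions in $h$ and $\zeta$.
\end{lemma}

\begin{proof}
Let $t_i^-=w_i-\iota_{i-1}$ and $t_i^+=w_i-\iota_i$. Each derivative of $t_i^\pm$ is $O(\min_\pm|t_i^\pm|)$, so the estimates below survive differentiation. For $j<i$, the product $t_j^+t_i^-$ obeys the bound in \eqref{i1}. Put
\[
\varrho=\bw_h-w_j=\sum_{i<j}t_i^++\sum_{i>j}t_i^- .
\]
The last two terms of \eqref{i1} are then estimated at once.

On $I_j$ the summands of $\varrho$ are $O(\delta^{1/2})$, and they are $O(\delta)$ if $|i-j|>1$. Expand $E=\sum_iW'(w_i)-W'(w_j+\varrho)$ in these summands. The linear coefficient of $t_{j+1}^-$ is $W''(\iota_j)-W''(w_j)=O(t_j^+)$, and that of $t^+_{j-1}$ is $O(t_j^-)$. This gives \eqref{i1}.

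By \eqref{i1}, the complement of $I_j$ contributes $O(\delta^{3/2})$ to \eqref{i2}. On $I_j$ we have $E=\varrho''-W''(w_j)\varrho+O(\varrho^2)$. Hence
\[
\int_{I_j}Ew_j'=\big[\varrho'w_j'-\varrho w_j''\big]_{\pp I_j}+O(\delta^{3/2}).
\]
Near the right endpoint, up to errors $O(\delta)$,
\[
t_j^+=-\iota_ja_je^{-\kappa_j(\zeta-h_j)},\qquad \varrho=-\iota_ja_je^{-\kappa_j(h_{j+1}-\zeta)} .
\]
So that endpoint contributes $-2\kappa_j^2a_j^2e_j+O(\delta^{3/2})$. The left endpoint is treated in the same way.
\end{proof}

We have
\begin{equation}\label{D0}
\cD_0w_j=-(\Box_\Gamma h_j+q\zeta)w_j'+\av{\nabla h_j,\nabla h_j}w_j'',\qquad \int\zeta w_j'^2=\sigma h_j .
\end{equation}
Thus, for $h\in\cT^0$ with $\delta$ small,
\begin{equation}\label{proj}
\int S(\bw_h)w_j'\,d\zeta=-\sigma\ve^2\cJ_j(h)+O\big(\delta^{3/2}+\ve^{2-\eta}\delta+\ve^{3-\eta}\big).
\end{equation}

\subsection{Improving the approximation}
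Let $h$ be admissible and $\cH=-\pp_\zeta^2+W''(\bw_h)$. Then
\begin{equation}\label{coer}
\int\psi'^2+W''(\bw_h)\psi^2\ge c\|\psi\|_{H^1}^2\qquad\text{if }\int\psi w_j'=0\text{ for all }j.
\end{equation}
For one layer this is the usual spectral gap above the positive eigenfunction $w'$. The general case follows by localizing with a partition $\sum\chi_i^2=1$, $|\chi_i'|\le C/L$. The same proof works on $|\zeta|<r/\ve$ without boundary conditions.

By \eqref{i1} and \eqref{coer}, the map
\[
(\psi,\la)\mapsto\Big(\cH\psi+\sum_j\la_jw_j',\ \big(\textstyle\int\psi w_j'\big)_j\Big)
\]
from $H^2\times\R^m$ to $L^2\times\R^m$ has a uniformly bounded inverse. Let $(\cH^{-1}F,\la)$ be the preimage of $(F,0)$. Commuting with $\pp_y$, $\pp_\zeta$ and $\zeta$, and testing the equation with $w_j'$, we find
\begin{equation}\label{inv}
F\in\cS^a\quad\Longrightarrow\quad \cH^{-1}F\in\cS^a,\qquad \sigma\la_j-\int Fw_j'\in\cT^{a+2}.
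\end{equation}

After shrinking $G$, extend $h$ admissibly to $\Gamma$ as $\chi h_j+(1-\chi)jML$, with $\chi$ a cutoff and $M$ large.

\begin{prop}\label{approx}
Assume $\cJ(h)\in\cT^1$ on $G$. For every $N\ge3$ there are $k$ and $\phi$ with $k-h\in\cT^1$ and $\phi\in\cS^2$, such that $S(\bw_k+\phi)\in\cS^N$ over a neighborhood of $\Gamma_K$. Moreover
\begin{equation}\label{phi}
|\pp_\zeta^l\phi|\le C_l\ve^2L^2,\qquad |\nabla_y\phi|\le C\ve^2L^3
\end{equation}
for $\ve<\ve_N$, with constants independent of $N$.
\end{prop}

\begin{proof}
Set $\phi_0=\cH^{-1}(E+\ve^2\cD_0\bw_h)$. The terms $(\Box_\Gamma h_j)w_j'$ in \eqref{D0} are annihilated by $\cH^{-1}$. The remaining source involves only $h$ and $\nabla h$, so \eqref{adm} and Lemma \ref{inter} give \eqref{phi} for $\phi_0$. By \eqref{inv} and the differentiated form of \eqref{proj}, the pair $(h,\phi_0)$ works for $N=3$. Later corrections to $\phi$ will lie in $\cS^3$, and so preserve \eqref{phi}.

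Suppose $(k,\phi)$ works for $N$. With $w_j$ centered at $k_j$, write
\[
P_j(k,\phi):=\int S(\bw_k+\phi)w_j'\,d\zeta=-\sigma\ve^2\cJ_j(k)+R_j(k,\phi).
\]
The remainder $R_j$ is the sum of the error in \eqref{i2} and the integrals against $w_j'$ of
\begin{gather*}
\ve^3\cD_1\bw_k,\qquad \ve^2\sum_{i\ne j}\cD_0w_i,\qquad \ve^2\cD\phi,\qquad (W''(w_j)-W''(\bw_k))\phi,\\
W'(\bw_k)+W''(\bw_k)\phi-W'(\bw_k+\phi).
\end{gather*}
By Lemma \ref{inter}, each contribution lies in $\cT^3$, and remains so when differentiated with respect to $k$, $\nabla k$ and $\nabla^2k$. Hence, for $\dot k\in\cT^{N-2}$,
\[
P(k+\dot k,\phi)-P(k,\phi)+\sigma\ve^2D\cJ(h)\dot k\in\cT^{N+1}.
\]
In the same way, $S(\bw_{k+\dot k}+\phi)-S(\bw_k+\phi)\in\cS^N$.

Now $D\cJ(h)=J+B$, with a matrix $B\in\cT^0$ such that $|B|\le CL$. Add $L|\dot k|^2$ to the usual energy density on $\Gamma$. Gr\"onwall's inequality then bounds the retarded inverse of $J+B$ on $L^2$, over compact sets, by $Ce^{C\sqrt L}=O(\ve^{-\eta})$. Higher Sobolev norms follow inductively by moving $B\dot k$ to the right-hand side. So this inverse preserves the classes $\cT^a$, for sources supported in a fixed compact set.

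Take a cutoff $\chi$ equal to $1$ near $\Gamma_K$ and supported where the induction hypothesis holds. Solve
\[
\sigma\ve^2D\cJ(h)\dot k=\chi P(k,\phi).
\]
Then $\dot k\in\cT^{N-2}$, and $P(k+\dot k,\phi)\in\cT^{N+1}$ near $\Gamma_K$. Finally add $\chi\cH^{-1}S(\bw_{k+\dot k}+\phi)\in\cS^N$ to $\phi$, with $\cH$ formed from $k+\dot k$. By \eqref{inv}, the new error lies in $\cS^{N+1}$ near $\Gamma_K$.
\end{proof}

\subsection{The global approximation}
Let $\chi_0(z)$ equal $1$ for $|z|\le r$ and vanish for $|z|\ge2r$. Put
\[
u^*=\mathbb I+\chi_0\,(\bw_k+\phi-\mathbb I).
\]
At any fixed positive distance from $\Gamma$, all derivatives of $u^*-\mathbb I$ are smaller than every power of $\ve$. So $S(u^*)=O(\ve^{N-s-1})$ in $C^s$ on a fixed neighborhood of $K$.

\section{Linear theory}

Fix a slab $\Sigma=[T_0,T_1]\times\R^n$ with $T_-<T_0<0$ and $T<T_1<T_+$. The functions in this section vanish for $t\le T_0$ and outside a fixed cone $\{|x|\le R'+t\}$. Only a compact part of $\Gamma$ is therefore involved. Let $V=W''(u^*)$.

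\begin{prop}\label{lin}
For each integer $s\ge0$ there is $C_s$, independent of $N$, such that for small $\ve$ the solution of $\Box\vp-\ve^{-2}V\vp=f$ satisfies
\[
\|\vp\|_{H^s(\Sigma)}\le\ve^{-C_s}\|f\|_{H^s(\Sigma)} .
\]
\end{prop}

\begin{proof}
{\bf 1.} We choose a time function and a multiplier. Near $\Gamma$ we have $t=t(y)+z\nu^0(y)$. Set $\tau=t(y)+\la(z)\nu^0(y)$, where $\la=0$ for $|z|\le r$, $\la=z$ for $|z|\ge r_1$, and $0\le\la'\le1+\theta$. Away from $\Gamma$ let $\tau=t$. Then
\[
\av{d\tau,d\tau}=-1-(1-\la'^2)(\nu^0)^2+O(r_1)<0
\]
if $\theta$ and $r_1$ are small. Any sufficiently small $r$ is allowed.

Let $X_0$ be a future timelike vector field which, for $|z|\le r$, is the $z$-independent lift of $-\nabla^\Gamma t$. Our multiplier is
\[
X=X_0+b(y,\zeta)\pp_\zeta .
\]
Here $b=X_0k_j$ on $I_j$, except that we interpolate within distance $1$ of the midpoints and cut $b$ off in $r/2<|z|<r$. Thus
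\[
|b|+|b_\zeta|\le CL,\qquad|\nabla_yb|\le CL^2 .
\]

Put $\Omega=\sum_j|w_j'|$. For $|z|\le r$,
\[
Xu^*=\sum_j(b-X_0k_j)w_j'+X\phi .
\]
Near the midpoints, $\Omega\le C\delta^{1/2}$. On $I_j$ we have $|w_i'|\le C\delta^{1/2}$ and $|w_i'|\Omega\le C\delta$ for $i\ne j$. With \eqref{adm} and \eqref{phi}, this gives
\begin{equation}\label{XV}
|XV|\le1,\qquad \int(|XV|+|b_\zeta|)\,\Omega^2\,d\zeta\le C\ve^2L^3 .
\end{equation}

{\bf 2.} We next work on a single fiber $|\zeta|<r/\ve$, with norms taken in $\zeta$. Write $\vp=\sum\gamma_jw_j'+\vp^\perp$, where $\vp^\perp$ is orthogonal to every $w_j'$. Then $|\gamma|\le C\|\vp\|$. For a large constant $M$ set
\[
\tilde V=\ve^{-2}V+M^2L^2,\qquad \mathsf N^2=\ve^{-2}\|\vp^\perp\|_{H^1}^2+M^2L^2\|\vp\|^2 .
\]
By \eqref{i1} and \eqref{phi}, $\|(-\pp_\zeta^2+V)w_j'\|\le C\ve^2L^2$. Integrate by parts in the terms containing $\gamma$; the boundary terms are exponentially small. Using \eqref{coer}, we obtain
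\begin{equation}\label{fib}
c\,\mathsf N^2\le\int(\vp_z^2+\tilde V\vp^2)\,d\zeta\le C\mathsf N^2,\qquad L\|\vp_\zeta\|\le C(M^{-1}+\ve L)\,\mathsf N ,
\end{equation}
with constants independent of large $M$. The same splitting gives, for any weight $\omega\ge0$,
\begin{equation}\label{wt}
\int\omega\,(\vp_z^2+\ve^{-2}\vp^2)\,d\zeta\le C\Big(\sup\omega+\frac1{\ve^2M^2L^2}\int\omega\,\Omega^2d\zeta\Big)\mathsf N^2 .
\end{equation}
For $\omega=z^2+\ve^2L^2$, the bracket is at most $C(r^2+M^{-2})$. For $\omega=|XV|+|b_\zeta|$ it is at most $CL$, by \eqref{XV}.

{\bf 3.} Let $Q=d\vp\otimes d\vp-\frac12(\av{d\vp,d\vp}+\tilde V\vp^2)\av{\cdot,\cdot}$, and define
\[
\mathcal E(s)=\int_{\tau=s}Q(X,-\nabla\tau)\,d\mu_s,\qquad d\mu_s\,ds=dx\,dt .
\]
For $|z|\ge r$ the density is comparable to $|D\vp|^2+\ve^{-2}\vp^2$. For $|z|\le r$ it is a positive definite form in $\nabla_y\vp$, plus
\[
\tfrac12(X_0\tau)(\vp_z^2+\tilde V\vp^2)+O(L|\vp_\zeta||\nabla_y\vp|).
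\]
Here $X_0\tau>0$ does not depend on $z$, and by \eqref{vol} the measure depends on $z$ only through a factor $1+O(z^2)$. Fix $r$ small and $M$ large. By \eqref{fib} and \eqref{wt}, the contribution of each fiber is then comparable to $\|\nabla_y\vp\|^2+\mathsf N^2$. In particular $\mathcal E$ controls $\int(|X\vp|^2+L^2\vp^2)\,d\mu_s$.

{\bf 4.} We have
\[
\operatorname{div}(QX)=(f-M^2L^2\vp)X\vp-\tfrac12\ve^{-2}(XV)\vp^2+Q\!:\!\nabla X .
\]
The integral of the first two terms over $\{\tau=s\}$ is bounded by $CL\mathcal E+C\int f^2d\mu_s$. The last term contributes $O(\mathcal E)$ from $|z|\ge r$. For $|z|\le r$,
\begin{align*}
Q\!:\!\nabla X={}&-\tfrac12(\operatorname{div}_\Gamma X_0)(\vp_z^2+\tilde V\vp^2)+O\big(L|\nabla_y\vp|^2+L^2|\vp_\zeta||\nabla_y\vp|\big)\\
&+O\big(z^2+\ve L|z|+|b_\zeta|\big)(\vp_z^2+\ve^{-2}\vp^2).
\end{align*}
Here we used \eqref{vol}, and the fact that the Lie derivative of the metric along $X_0$ has no $dz$ component. The coefficient $\operatorname{div}_\Gamma X_0$ is constant on each fiber. So Step 2 gives
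\[
\mathcal E'\le CL\,\mathcal E+C\int f^2d\mu_s .
\]
Since $e^{CL}=\ve^{-C}$, this proves the case $s=0$. The other cases follow by induction from $\|\vp\|_{H^{s+1}}\le C\|f+\ve^{-2}V\vp\|_{H^s}$ and $\|V\|_{C^s}\le C\ve^{-s}$.
\end{proof}

\section{The proof of Theorem \ref{t1}}

Fix $s>l+n+1$. Let $\chi$ equal $1$ near $K$ and be supported in the interior of $\Sigma$, in the set where $S(u^*)=O(\ve^{N-s-1})$ in $C^s$. We solve
\[
\Box\vp-\ve^{-2}V\vp=\ve^{-2}\big[W'(u^*+\vp)-W'(u^*)-V\vp-\chi S(u^*)\big]
\]
with zero data at $t=T_0$. On the ball of radius $\rho\le1$ in $H^s(\Sigma)$, the right side is Lipschitz in $\vp$ with constant $C\ve^{-s-2}\rho$. Take $\rho=\ve^{C_s+s+3}$, and then take $N$ large. By Proposition \ref{lin} we have a contraction. Its fixed point is smooth, by the regularity theory for $\Box$. The function $u_\ve=u^*+\vp$ solves \eqref{eq} near $K$, and the stated estimates follow from Proposition \ref{approx}.

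The converse is contained in the next lemma.

\begin{lemma}\label{conv}
Suppose $h\in\cT^0$, $\|h\|_{C^2}\le CL$ and $\delta\to0$ uniformly. Suppose that solutions of \eqref{eq} satisfy $|u_\ve-\bw_h|\le\rho\le C\ve$ in $\cN$. Then, on compact subsets of $G$,
\[
\delta\le C\ve^2L,\qquad|\cJ(h)|\le C\rho^2/\ve^2+o(1).
\]
\end{lemma}

\begin{proof}
With $\vp=u_\ve-\bw_h$ we have $S(\bw_h)=(\cH-\ve^2\cD)\vp+O(\rho^2)$. Multiply by $\xi(y)\chi(z)w_j'$, where $\xi$ is a mollifier of width $\ve^{1/3}$ centered at $y_0$ and $\chi$ is a fixed cutoff. Integrate, and move all derivatives off $\vp$. By \eqref{i1}, the linear term is $O(\rho\,\ve^{-\eta}(\delta+\ve^{4/3}))$.

On the support of $\xi$, the function $\delta$ is comparable to $\delta(y_0)$, and $\ve^2\cJ(h)$ oscillates by $O(\ve^{1/3-\eta}(\delta+\ve^2))$. So \eqref{proj} gives, at $y_0$,
\[
\ve^2|\cJ(h)|\le C\big(\delta^{3/2}+\ve^{1/4}(\delta+\ve^2)+\rho^2\big).
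\]
Since $c_je_j=\ve^2\sum_{i\le j}(\cJ_i(h)-Jh_i)$, we get $\delta\le C\ve^2L+o(\delta)$. Both claims follow.
\end{proof}

\section{The proof of Theorem \ref{t2}}

For (a), let $v$ be a positive Jacobi field and take $h_j=jMLv$ with $M$ large. Then $e_j\le\ve^3$ near $\Gamma_K$, so $\cJ(h)\in\cT^1$ and Theorem \ref{t1} applies.

For (b) and (c), let $m\ge2$ and write
\[
h_{j+1}-h_j=L\alpha_j+g_j,\qquad \alpha_j=\frac{2L-\log L+\log c_j}{\kappa_jL},\qquad \mu_j=e^{-\kappa_jg_j}=\frac{c_je_j}{\ve^2L}.
\]
Let $\sC$ be the matrix of order $m-1$ given by $(\sC\mu)_j=2\mu_j-\mu_{j-1}-\mu_{j+1}$, where $\mu_0=\mu_m=0$. Its principal submatrices have nonnegative inverses with positive diagonal. In particular $b=\sC^{-1}\alpha$ tends to a vector with positive entries. By \eqref{toda},
\begin{equation}\label{gap}
\mathcal F(g):=\sC^{-1}Jg+L(qb-\mu)=\sC^{-1}\big(\cJ_{j+1}(h)-\cJ_j(h)\big)_j .
\end{equation}
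If $\sum h_j=0$ then $\sum\cJ_j(h)=0$, so $\mathcal F(g)$ determines $\cJ(h)$.

\subsection{The case $q>0$}
Let $\mathcal M\subset\operatorname{int}\mathcal M'$ be compact time slabs of $\Gamma$ on which $q>0$, with $\Gamma_K\subset\operatorname{int}\mathcal M$. Starting from $g^{-1}=0$, define
\[
g^{N}_j=-\kappa_j^{-1}\log\big(qb+L^{-1}\sC^{-1}Jg^{N-1}\big)_j .
\]
By induction, $\mathcal F(g^N)=\sC^{-1}J(g^N-g^{N-1})=O(L^{-N})$ in $C^\infty$. The linearization at $g^N$ is the formally self-adjoint operator
\[
P_L=\sC^{-1}J+B_L,\qquad B_L=L\operatorname{diag}\big(\kappa_je^{-\kappa_jg^N_j}\big).
\]
The matrix $B_L/L$ is a smooth function of $(y,L^{-1},L^{-1}\log L)$. So, for large $L$, we have $c\le\pp_LB_L\le C$ and $|\pp_L^2B_L|\le C$.

The Cauchy problem for $P_L$ may lose a factor $e^{C\sqrt L}$, which is too much here. We therefore prescribe no initial data.

\begin{lemma}
For each $s\in\mathbb N$ there is $N_0$ with the following property. For every $N$ there are arbitrarily large $L$ for which $P_L$ has a right inverse on $H^s(\mathcal M)$ of norm at most $L^{N_0}$.
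\end{lemma}

\begin{proof}
Write $\|\cdot\|_a$ for spacetime Sobolev norms. Suppose that the conclusion fails for all $L\in[L_0,L_0+1]$, with $L_0$ large. By duality, for each such $L$ there is $\psi$ supported in $\mathcal M$ with $\|\psi\|_{-s}=1$ and $\|P_L\psi\|_{-s}\le L^{-N_0}$.

We first regularize $\psi$. The retarded inverse $\mathcal G$ of $\sC^{-1}J$ gains one derivative. Iterate the identity $\psi=\mathcal GP_L\psi-\mathcal GB_L\psi$ a total of $a=2s+4$ times. On $\mathcal M'$ this gives $\psi=\psi_1+\psi_2$, with
\[
\|\psi_1\|_{s+4}\le CL^a,\qquad \|\psi_2\|_{-s}\le CL^{a-N_0}.
\]
Let $\chi=1$ on $\mathcal M$, with support in $\operatorname{int}\mathcal M'$. Put $\xi=\chi\psi_1=\psi-\chi\psi_2$. Then $\|\xi\|_0\ge c$, and
\[
\|P_L\xi\|_{s+2}\le CL^{a+1},\qquad\|P_L\xi\|_{-s-2}\le CL^{a+1-N_0}.
\]
Interpolating and normalizing, we obtain $\xi_L$ with
\[
\|\xi_L\|_0=1,\qquad\|\xi_L\|_1\le CL^a,\qquad\|P_L\xi_L\|_0\le CL^{a+1-N_0/2}.
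\]

Take $d=\lceil L_0^{na+1}\rceil$ and $L_i=L_0+id^{-3}$ for $1\le i\le d$. Let $B'=\pp_LB_L|_{L_0}$. By self-adjointness,
\[
|\av{(B_{L_i}-B_{L_j})\xi_{L_i},\xi_{L_j}}|\le CL_0^{a+1-N_0/2}\le Cd^{-5},
\]
if $N_0$ is large in terms of $a$ and $n$ only. Hence $|\av{B'\xi_{L_i},\xi_{L_j}}|\le Cd^{-2}$ for $i\ne j$. The Gram matrix of the $\xi_{L_i}$ thus has its eigenvalues between two positive constants. Weyl's law for an auxiliary Riemannian metric on $\mathcal M'$ gives
\[
cd^{1+2/n}\le\sum_i\|\xi_{L_i}\|_1^2\le CdL_0^{2a}.
\]
So $d\le CL_0^{na}$, a contradiction.
\end{proof}

Given $s>n+2$, take $N=2N_0+3$ and a large $L$ from the lemma. The nonlinear part of $\mathcal F$ at $g^N$ is $L$ times a quadratically small term. A contraction in the ball of radius $L^{-N_0-2}$ about $g^N$ gives a solution $g\in H^s(\mathcal M)$ of $\mathcal F(g)=0$, with $\|g-g^0\|_s<1$. Replace it by a smooth approximation that satisfies the same bound and $\|\mathcal F(g)\|_{s-2}\le\ve=e^{-L}$.

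Now let $s\to\infty$, with $L=L_s\to\infty$. Along this sequence $g$ is bounded in every $C^l$, and $\mathcal F(g)\in\cT^1$. Theorem \ref{t1} proves (b).

\subsection{Necessity}
Suppose that $\Gamma$ carries $m\ge2$ layers, and put $\gamma=g/L$. By Lemma \ref{conv} and \eqref{gap}, near $\Gamma_K$,
\begin{equation}\label{mu}
\mu=qb+\sC^{-1}J\gamma+O(1/L),\qquad \mu_j=e^{-\kappa_jL\gamma_j}.
\end{equation}
Along a subsequence, $\gamma\to\bar\gamma$ in $C^\infty$ and $\mu\to\bar\mu$ uniformly. The limits are smooth and nonnegative, and
\[
\bar\mu_j\bar\gamma_j=0,\qquad \sC\bar\mu=q\bar\alpha+J\bar\gamma,\qquad\text{where }\bar\alpha_j=2/\kappa_j .
\]

For $S\subset\{1,\dots,m-1\}$, let $b^S$ be the vector supported in $S$ with $(\sC b^S)_j=\bar\alpha_j$ for $j\in S$. Its entries in $S$ are positive, so these vectors are distinct. On the open set $\{\bar\mu_j>0\}$ we have $J\bar\gamma_j=0$. Therefore
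\[
\prod_S|\bar\mu-qb^S|^2\equiv0 .
\]
At each point some factor vanishes to infinite order. By the hypothesis on $q$, only one factor does so at any point of $\Gamma_K$. Each such condition defines a closed set, and $\Gamma_K$ is connected. So $\bar\mu=qb^S$ on $\Gamma_K$ for a single $S$.

If some $j\notin S$, then $(\sC b^S)_j\le0$. The function $\bar\gamma_j+\bar\alpha_j-(\sC b^S)_j$ is then positive and solves $Jv=0$ on $\Gamma_K$. It extends to a positive Jacobi field.

It remains to treat $S=\{1,\dots,m-1\}$. Then $q\ge0$ on $\Gamma_K$, and $\bar\gamma=0$ there, because $\{q>0\}$ is dense. Thus
\[
M:=\|\gamma\|_{L^\infty(\Gamma_K)}+1/L\to0 .
\]
By Taylor's formula and compactness, there is $l$ such that every ball of small radius $\rho$ in $\Gamma_K$ contains a point where $q\ge c\rho^l$. Put $\eta=1/(2l+2)$. Interpolation gives $\|\gamma\|_{C^2}\le CM^{1-\eta}$, so by \eqref{mu}
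\begin{equation}\label{mu2}
\mu=qb+O(M^{1-\eta}).
\end{equation}

Given $y\in\Gamma_K$, choose $y'$ within distance $M^{2\eta}$ with $q(y')\ge cM^{1-2\eta}$. By \eqref{mu2}, $cM^{1-2\eta}\le\mu_j(y')\le C$. Hence $|\gamma(y')|\le CL^{-1}\log L$. Also $|\gamma(y)-\gamma(y')|\le CM^{1+\eta}$. Since $y$ is arbitrary, it follows that $M\le CL^{-1}\log L$.

Consequently $L|\gamma(y)-\gamma(y')|\to0$, and so $\mu_j(y)\ge cM^{1-2\eta}$. Now \eqref{mu2} shows that $q(y)>0$. This proves (c). \qed

\section{The proof of Theorem \ref{t3}}

\subsection{Two space dimensions}
Let $s=\nu^0$ be the time component of the normal. By translation invariance, $\Box_\Gamma s=-qs$. When $n=2$, the traceless operator $A$ satisfies $A^2=\frac q2\operatorname{Id}$. The tangential part of $\pp_t$ has squared length $-(1+s^2)$, so $\av{\nabla s,\nabla s}=-\frac q2(1+s^2)$. Thus
\[
J(F(s))=q\big[F-sF'-\tfrac12(1+s^2)F''\big].
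\]
The bracket vanishes for $F(s)=1+s\arctan s$, and $F\ge1$.

\subsection{Noncompact slices}
We write $C^\pm$ and $I^\pm$ for causal and chronological futures and pasts in $\Gamma$. We use standard causality theory \cite{ON} and the support properties of Green's operators \cite{BGP}.

Suppose there is no positive Jacobi field. By the Hahn--Banach theorem, some probability measure $\mu$ with support $F\subset\Gamma_K$ annihilates all smooth solutions of $Jv=0$. The advanced and retarded solutions of $J\psi=\mu$ then coincide. So $\psi$ is a distribution with compact support in $C^-(F)\cap\{t\ge0\}$. In particular, there is $k_0$ such that
\begin{equation}\label{ann}
\int v\,d\mu=0\quad\text{whenever }v\in C^{k_0-1}\text{ and }Jv=0\text{ near }C^-(F)\cap\{t\ge0\}.
\end{equation}

Fix $T_-<t_0<t_1<0$. The set $C^-(F)\cap\{t=t_0\}$ is compact, so it has a boundary point $p$ in the connected noncompact slice. Then $p\notin I^-(F)$, and a null geodesic $\gamma$ joins $p$ to $F$. Choose $p'\in\gamma$ with $t_0<t(p')<t_1$. Let $\gamma_1$ be the part of $\gamma$ from time $t_1$ to its last point in $F$.

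A causal curve from $p$ to $F$ with a corner would give $p\in I^-(F)$. So would a point of $\gamma_1$ conjugate to $p'$. Hence there is no such conjugate point, and
\[
C^+(p')\cap C^-(F)\cap\{t\ge t_1\}=\gamma_1 .
\]
Let $c$ be a future timelike curve with $c(0)=p'$. The null geodesics close to $\gamma$ that leave the points $c(s)$ foliate a compact neighborhood $O$ of $\gamma_1$. Setting $\theta=s$ along them defines a smooth function with future-increasing values and null gradient.

The sets
\[
Z_\eta=O\cap C^-(F)\cap\{\theta\ge-\eta,\ t\ge t_1\}\subset C^+(c(-\eta))
\]
decrease to $\gamma_1$ as $\eta\downarrow0$. For small $\eta$ they lie in the interior of $O$. As $\theta$ is nondecreasing along future causal curves in $O$, such a curve cannot leave $Z_\eta$ without leaving $C^-(F)$.

We now use a progressing wave. We have
\[
J\big(a(\theta+\eta)_+^k\big)=k\big(2\av{\nabla\theta,\nabla a}+a\Box_\Gamma\theta\big)(\theta+\eta)_+^{k-1}+(Ja)(\theta+\eta)_+^k .
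\]
Solving transport equations near $\gamma_1$, we find $a_{k_0}>0$ and $a_{k_0+1},\dots,a_N$, independent of $\eta$, such that
\[
v_1=\chi\sum_{k=k_0}^Na_k(\theta+\eta)_+^k\qquad\text{satisfies}\qquad Jv_1=f:=\chi\,(Ja_N)(\theta+\eta)_+^N
\]
near $C^-(F)\cap\{t\ge t_1\}$, for small $\eta$. Here $\chi$ is a fixed cutoff equal to $1$ near $\gamma_1$.

Solve $Jv_2=f$ with zero data at $t_1$. For large $N$, the function $v_2$ is bounded in $C^{k_0+1}$ uniformly in $\eta$. It vanishes in $C^-(F)\setminus Z_\eta$. Taylor's formula along past timelike curves gives $|v_2|\le C(\theta+\eta)^{k_0+1}$ on $F\cap Z_\eta$. So, for small $\eta$, the function $v_1-v_2$ is nonnegative on $F$ and positive on $F\cap\gamma_1$. This contradicts \eqref{ann}, and (a) is proved.

\subsection{A tube supported by short waves}
The rest of the paper proves (b), and its notation is independent of Sections 2--5. We first work in $\R^{1+3}$, with cylindrical coordinates $(r,\vartheta,x_3)$. Let $\beta\ge1$ and $1/\la\in\mathbb N$. Consider the hypersurface
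\begin{equation}\label{tube}
r=1+\la U(t,x,Y),\qquad x=(\vartheta-t)/\la,\quad Y=(\beta/\la)^{1/2}x_3,
\end{equation}
where $U$ is $2\pi$-periodic in $x$ and $Y$. We write $p=U_x$. Brackets $\av\cdot$ now denote the mean over $\mathbb T^2$, and a prime denotes $d/dt$.

The area element is $\sqrt{1+\la Q}$, with
\[
Q=(2U+\la U^2)(1-p^2)+(1+\la U)^2(2pU_t-\la U_t^2+\beta U_Y^2).
\]
Write $\sqrt{1+\la Q}=1+\la(\ell_0+\la\ell_1)$. Then
\begin{align*}
\ell_0&=pU_t+U(1-p^2)+\tfrac\beta2U_Y^2,\\
\ell_1|_{\la=0}&=\tfrac12U^2(1-p^2)-\tfrac12U_t^2+2UpU_t+\beta UU_Y^2-\tfrac12\ell_0^2 .
\end{align*}
The minimal surface equation is the Euler--Lagrange equation $\cP(U)=\cP_0(U)+\la\cP_1(U)=0$ of $\ell_0+\la\ell_1$, where
\[
\cP_0(U)=2p_t+\beta U_{YY}-2Up_x-p^2-1 .
\]

The equation $\cP_0=0$ does not determine $\av U$, so we need one more relation. Put
\[
\mathsf m=\pp\ell_1/\pp U_t,\qquad\mathsf n=p\,\mathsf m+\pp\ell_1/\pp U,\qquad Z(U)=\av{\mathsf m}'-\av{\mathsf n}.
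\]
For every $U$ we have
\[
\av\cP=\av{p^2}-1+\la\av{\mathsf m}'-\la\av{\pp\ell_1/\pp U},\qquad\av{p\cP}=\av{p^2+\la p\,\mathsf m}' .
\]
Therefore
\begin{equation}\label{Z}
\la Z(U)'=\av{\cP(U)}'-\av{p\,\cP(U)} .
\end{equation}

Let $Z_0$ be $Z$ at $\la=0$, where $\mathsf m=-U_t+2Up-p\ell_0$ and $\mathsf n=\ell_0-pU_t+U(3p^2-1)$. Integration by parts gives
\[
\av{U_t\cP_0}=-\av{\ell_0-pU_t}',\qquad\av{Up\,\cP_0}=\av{Up^2}'-\av{p\ell_0}.
\]
With $\cB(U)=\av{U(1+p^2)}$, we conclude that
\begin{equation}\label{Z0}
Z_0(U)'=-\big(\cB''+3\cB-4\av U\big)'+\av{Up\,\cP_0}''+\av{U_t\cP_0}.
\end{equation}

\begin{lemma}\label{sing}
Fix $\beta$ and $l$. Let $U_0$ be smooth on $[-1,2]\times\mathbb T^2$, with $\cP_0(U_0)=0$ and $Z_0(U_0)'=0$. For small $\la$ there are smooth solutions $U_\la$ of $\cP=0$ on $[-\frac12,2]\times\mathbb T^2$ that converge to $U_0$ in $C^l$.
\end{lemma}

The proof is in Appendix \ref{app}. We now construct $U_0$ as a superposition of $N$ waves of slope $a=N^{-1/2}$. For $k\in\mathbb Z^N$ put
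\[
\Omega(k)=\sum_{i<j}k_ik_j(s_i-s_j)^2 .
\]
Choose integers $s_1,\dots,s_N$ so that $\Omega(k)\neq0$ whenever $k\in\{-1,0,1\}^N$ has at least two nonzero entries. This only requires avoiding the zeros of finitely many nonzero polynomials. Let $\theta_j=x+s_jY-\frac\beta2s_j^2t$.

Let $\Pi$ remove the mean $\av\cdot_x$ in $x$. For $p$ with $\av p_x=0$, consider
\begin{equation}\label{HS}
\begin{gathered}
2p_t+\beta\pp_x^{-1}p_{YY}=\Pi(2Vp_x+p^2),\\
V=\pp_x^{-1}p-\beta^{-1}\pp_Y^{-2}\big(\av{p^2}_x-\av{p^2}\big),
\end{gathered}
\end{equation}
where all primitives have mean zero. This flow conserves $\av{p^2}$, and if $\av{p^2}=1$ then $\cP_0(V)=0$. The linear term is skew on every $H^s$. The usual energy method for transport equations therefore gives local well-posedness in $H^s$, $s\ge3$, and stability near smooth approximate solutions, uniformly in $\beta\ge1$.

Let $\pi(t,x)$ be the local $Y$-independent solution with $\pi(0,x)=\sqrt2\cos x$. For large $N$, each $p_j=a\,\pi(at,\theta_j)$ solves \eqref{HS} on $[-1,2]$. The sum $\sum p_j$ leaves an error $O(1/\beta)$, plus cross terms. The cross terms are rapidly convergent series in $e^{i(k\theta_i+l\theta_j)}$ with $i\ne j$ and $kl(k+l)\ne0$. Their coefficients are smooth in $t$ and independent of $\beta$. The left side of \eqref{HS} multiplies such an exponential by a number of modulus
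\[
\beta|kl|(s_i-s_j)^2/|k+l|\ge\beta/2 .
\]
So a corrector of size $O(1/\beta)$ reduces the whole error to $O(1/\beta)$ in each $H^s$. By stability, for large $\beta$ the solution with $p(0)=\sum p_j(0)$ exists on $[-1,2]$. It satisfies
\begin{equation}\label{sum}
\av{p^2}=1,\qquad p=\sum_jp_j+O(1/\beta)\quad\text{in each }H^s .
\end{equation}

For any function $c(t)$,
\[
U_0=c'(t)+V(t,x+c(t),Y)
\]
also solves $\cP_0=0$, and $\cB(U_0)=2c'+\cB(V)$. We choose $c$ so that $f=\cB(U_0)$ solves $f''+f=-2\cB(V)$ with zero data at $t=0$. Then $Z_0(U_0)'=0$ by \eqref{Z0}, and $c'$ is bounded uniformly in $\beta$. From now on the shift $c(t)$ is included in $\theta_j$, $p$ and $V$.

\subsection{Absence of positive Jacobi fields}
We shall use an elementary fact about finite measures on $(0,1)$, with $\|\cdot\|$ the total mass:
\begin{equation}\label{ode}
f'''=f_1''+f_0'\quad\Longrightarrow\quad\|f\|_{L^\infty}\le C(\|f\|+\|f_0\|+\|f_1\|).
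\end{equation}
Indeed, $f$ differs from a quadratic polynomial by a function bounded by $\|f_0\|+\|f_1\|$.

\begin{prop}\label{obs}
Take $N$ large, then $\beta$ large, then $\la$ small. No nonzero finite measure $v\ge0$ on $(0,1)\times\mathbb T^2$ solves $D\cP(U_\la)v=0$.
\end{prop}

\begin{proof}
Suppose that, for a sequence $\beta\to\infty$, such measures of mass $1$ exist for arbitrarily small $\la$.

{\bf 1.} Let $\la\to0$ with $\beta$ fixed. Linearizing \eqref{Z} gives $(DZ(U_\la)v)'=0$. This has the form
\[
\av{a_2v}'''+\av{a_1v}''+\av{a_0v}'=0,
\]
where the coefficients converge and $a_2\to-(1+p^2)$. By \eqref{ode}, $\av v$ is bounded, so no mass is lost at $t=0,1$. The weak limit, still called $v$, has mass $1$ and solves
\[
\mathcal Lv:=2v_{xt}+\beta v_{YY}-2(U_0v_x)_x-2p_xv=0 .
\]

Set $b=1-p^2-2U_0p_x$ and $B=\av{bv}$. Then $B=D\cB(U_0)v$. Also $\mathcal LU_0=b$, $\mathcal L1=-2p_x$ and $\av b=2$. Linearize \eqref{Z0}, and test $\mathcal Lv=0$ with $\chi(t)U_0$ and with $\chi(t)$. We get
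\begin{equation}\label{three}
(B''+3B-4\av v)'=0,\qquad B=2\av{pv}',\qquad\av{p_xv}=0 .
\end{equation}

{\bf 2.} We claim that $\av v$ is bounded uniformly in $\beta$. In this step constants may depend on $N$. By \eqref{ode} and \eqref{three}, $B$ is bounded. The Fourier coefficients of $v$ satisfy
\[
2ik\,\hat v_{kl}'-\beta l^2\hat v_{kl}=O\big((1+k^2)\av v\big),\qquad\int_0^1|\hat v_{kl}|\,dt\le1 .
\]
Hence $|\hat v_{kl}|\le C|k|$ for $k\neq0$, and $|\hat v_{0l}|\le C\av v/\beta$ for $l\ne0$. Since $b$ is uniformly smooth in $(x,Y)$, this gives $|B-2\av v|\le C+C\av v/\beta$. The claim follows.

{\bf 3.} Let $\beta\to\infty$. Along a subsequence, $\av{ve^{ik\cdot\theta}}$ converges weakly-$*$ in $L^\infty(0,1)$ to some $v_k$, for every $k\in\mathbb Z^N$. We have $\int v_0=1$. Moreover
\[
\mathcal L(\chi(t)e^{ik\cdot\theta})=\beta\,\Omega(k)\chi e^{ik\cdot\theta}+O(1),
\]
so $v_k=0$ if $\Omega(k)\neq0$. This applies to every $k$ with exactly two nonzero entries. It also applies to all nonzero multiples of the vectors used in choosing the $s_j$.

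Let $l\ne0$. Test $v$ against the nonnegative product $\prod_j(1+\cos(l\theta_j-\alpha_j))$, and vary the phases $\alpha_j$. With $\mathbf e_j$ the basis vectors of $\mathbb Z^N$, we obtain
\begin{equation}\label{riesz}
\sum_{j=1}^N|v_{l\mathbf e_j}|\le v_0\quad\text{a.e.}
\end{equation}

Let $\bar B$ and $\bar P$ be the limits of $B$ and $\av{pv}$. By \eqref{three}, $B=\av{(1-p^2-2Vp_x)v}$. Insert \eqref{sum}. The cross terms disappear in the limit. The $j$th diagonal term of $p^2+2Vp_x$ is $a^2\Phi(at,\theta_j)$, where $\Phi$ is a fixed smooth function of mean $-1$. So \eqref{riesz} yields
\[
|\bar B-2v_0|\le Ca^2v_0,\qquad|\bar P|\le Ca\,v_0 ,
\]
with constants now \emph{independent of $N$}.

For large $N$ we thus have $v_0\le\bar B\le3v_0$. By \eqref{ode} and \eqref{three}, $0\le\bar B\le C$. Since also $\int\bar B\ge1$, there is an absolute constant $c>0$ such that
\[
c\le\int_0^1t(1-t)\bar B\,dt=-2\int_0^1(1-2t)\bar P\,dt\le Ca .
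\]
This is false for large $N$.
\end{proof}

The normal component of $\pp_r$ along \eqref{tube} is $\omega=(1+\la U)/\sqrt{1+\la Q}$, and $D\cP(U_\la)v$ is a nowhere vanishing multiple of $J(\omega v)$. So the tube supports no nonzero periodic finite measure $v\ge0$ with $Jv=0$ for $0<t<1$. Also $D\cP(U_\la)\omega^{-1}\to-2p_x$ as $\la\to0$. Hence $q=J1$ changes sign.

\subsection{Closing the tube}
Call a hypersurface with compact slices \emph{obstructed} if no nonzero finite measure $v\ge0$ on $\{0<t<1\}$ solves $Jv=0$. By averaging, this property passes from a quotient by a finite group of symmetries to the hypersurface itself.

It is also stable under small smooth changes of the coefficients of $J$. Indeed, integrate $Jv=0$ over the slices. This gives $f''=f_1'+f_0$, where $f$ is comparable to the mass of $v$ on a slice and $|f_i|\le Cf$. By \eqref{ode}, solutions of mass $1$ for a convergent sequence of operators have a weak limit of mass $1$.

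Multiply the tube by $\R^{n-3}$ and pass to a quotient. We obtain an embedded obstructed hypersurface in $\R^{1+2}\times(\R/\ell\mathbb Z)^{n-2}$, with $\ell=2\pi(\la/\beta)^{1/2}$. Let $y$ be one of the periodic coordinates, and let $R=j\ell/2\pi$ with $j$ a large integer. The map
\[
(x_1,y)\mapsto(R+x_1)e^{iy/R}
\]
pulls the Euclidean metric back to $dx_1^2+(1+x_1/R)^2dy^2$, which tends to $dx_1^2+dy^2$ as $j\to\infty$.

Solve the minimal surface equation in the new metric with the same Cauchy data. For graphs over the old hypersurface this is a quasilinear wave equation. So the solution exists on an interval containing $[0,1]$ in its interior, and converges smoothly to the old one as $j\to\infty$. For large $j$, its $j$-fold cover is embedded and obstructed in a flat spacetime with one periodic direction fewer. After $n-2$ such steps we have a closed obstructed hypersurface in $\R^{1+n}$, on which $q$ still changes sign.

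Finally, write it as a graph over a nearby analytic hypersurface, and approximate its Cauchy data by analytic data. A smooth solution of an analytic quasilinear hyperbolic equation with analytic data is analytic \cite{AM}. The resulting $\Gamma$ is obstructed, and $q$ changes sign. In particular $q$ has no zero of infinite order. Theorems \ref{t1} and \ref{t2}(c) complete the proof of (b). \qed

\appendix
\section{The short-wave limit}\label{app}

\begin{proof}[Proof of Lemma \ref{sing}]
Let $p_0=\pp_xU_0$ and $f=\cP_1(U_0)$. Averaging $\cP_0(U_0)=0$ gives $\av{p_0^2}=1$. By \eqref{Z},
\[
\av f'-\av{p_0f}=Z(U_0)'=O(\la).
\]
Take $\chi(t)$ equal to $1$ near $t=-1$ and to $0$ for $t\ge-\frac12$. Put $F=\chi f+\chi'\av fp_0$. Then $\av F'-\av{p_0F}=O(\la)$ as well.

We solve $\cP(U)=\la F$ with $U=U_0+\psi$ and $\psi=0$ near $t=-1$. By \eqref{Z},
\begin{equation}\label{Zpsi}
(Z(U)-Z(U_0))'=-\av{F\psi_x}+O(\la),
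\end{equation}
where the last term does not depend on $\psi$ and may be differentiated.

Let $D=\pp_t-M\pp_x$, with $M$ large, and $\pp=(D,\pp_x,\pp_Y)$. The principal part of $\cP_1$ is $a^{\mu\nu}\pp_\mu\pp_\nu$, with
\[
a^{00}=\pp\mathsf m/\pp U_t=-(1+p^2)+O(\la).
\]
So for small $\la$ we have a quasilinear wave equation, and an a priori bound suffices. Fix $s\ge l+10$. With norms on $\mathbb T^2$, set
\[
\mathsf N^2=\sum_{|\alpha|\le s}\big(\|\pp^\alpha\psi\|_{H^1}^2+\la\|D\pp^\alpha\psi\|^2\big),\qquad \mathsf N_-^2=\sum_{|\alpha|\le s-1}\|\pp^\alpha\psi\|_{H^1}^2 .
\]
Note that $\mathsf N_-\le C\int_{-1}^t\mathsf N$. We work on an interval where $\mathsf N\le\la^{1/4}$. Constants $C_0$ are independent of $M$, and $\la$ is small in terms of $M$.

The quantity $\mathsf N_-$ controls all derivatives of $\psi$ of order at most $s$, except $D^s\psi$. Differentiating \eqref{Zpsi} $s-3$ times gives $\av{a^{00}D^s\psi}=O(\mathsf N_-+\la)$. By Poincar\'e's inequality, every $\xi=\pp^\alpha\psi$ with $|\alpha|\le s$ satisfies
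\begin{equation}\label{poin}
\|\xi\|\le C_0(\|\xi_x\|+\|\xi_Y\|)+C(\mathsf N_-+\la).
\end{equation}

Differentiating the equation, we find
\[
2\pp_xD\xi+2\big((M-U)\xi_x\big)_x+\beta\xi_{YY}-2p_x\xi+\la a^{\mu\nu}\pp_\mu\pp_\nu\xi=R+\la R_1 .
\]
Here $R$ comes from $\cP_0$, and
\[
\|R\|\le C\mathsf N,\qquad\|R_1\|\le C(1+\la^{-1/2}\mathsf N).
\]
Multiply by $-2D\xi$ and integrate. The first term drops out. With
\[
\mathsf e=\big\langle\la|a^{00}|(D\xi)^2+2(M-U)\xi_x^2+\beta\xi_Y^2+2p_x\xi^2+\la a^{ij}\xi_i\xi_j\big\rangle ,
\]
where $i,j$ are spatial indices, we obtain
\[
\mathsf e'=-2\av{R\,D\xi}+O(\mathsf N^2+\la).
\]

If $\pp^\alpha\ne D^s$, then $\|D\xi\|\le\mathsf N$, and the remaining term is $O(\mathsf N^2)$. If $\pp^\alpha=D^s$, then $\psi$ enters $R$ with at most $s-1$ derivatives $D$ and at most two derivatives $\pp_x$. So $\|R\|_{H^{-1}}\le C\mathsf N_-$ and $\|DR\|_{H^{-1}}\le C\mathsf N$, and we write $\av{R\,D\xi}=\av{R\xi}'-\av{\xi\,DR}$. In both cases
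\[
\mathsf e(t)\le C\Big(\mathsf N_-\mathsf N+\int_{-1}^t\mathsf N^2+\la\Big).
\]

Finally, $|\av{p_x\xi^2}|\le C_0\|\xi\|\|\xi_x\|$. In view of \eqref{poin}, we may fix $M$ so large that
\[
\sum_\alpha\mathsf e\ge c\,\mathsf N^2-C(\mathsf N_-^2+\la^2).
\]
Gr\"onwall's inequality gives $\mathsf N^2\le C\la$. This improves the assumed bound. The solution therefore exists up to $t=2$ and converges to $U_0$ in $C^l$. For $t\ge-\frac12$ it solves $\cP(U)=0$.
\end{proof}

\end{document}
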